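\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{nota}[prop]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\av}{\tau_{\mathrm{av}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Free compositions of subfactors and finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
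\maketitle

\begin{abstract}
We show that if the principal graph of an irreducible finite depth subfactor agrees with
that of a free composition for sufficiently many depths, then the subfactor is of the form
$Q^G\subset Q\rtimes H$ for finite groups $G$ and $H$. The number of depths depends only on
an upper bound for the index. We deduce that two nontrivial unitary fusion categories can be
made free to arbitrarily high order inside a third if and only if both are pointed.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The classification of subfactors relies on theorems which turn a few depths of a principal
graph into information about the whole subfactor. Popa \cite{Popa} and Bigelow and Penneys
\cite{BP} proved that above index $4$, a principal graph which stops branching for a short
while beyond its initial arm must end in finite tails. Calegari, Morrison and Snyder \cite{CMS}
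and Calegari and Guo \cite{CG} used cyclotomicity of the index to eliminate all but finitely
many graphs obtained by attaching arms to a fixed graph.

These tools say little about subfactors with an intermediate subfactor $N\subset Q\subset M$.
Given the two halves, there is a \emph{free composition} \cite{BJ1,BJ2}, which has infinite
depth, and every other composition satisfies additional relations. The basic question is how
late the first relation can appear. Two answers are known, and they point in opposite directions.
\begin{enumerate}
\item[(1)] Bisch and Haagerup \cite{BH} studied $Q^G\subset Q\subset Q\rtimes H$, where $G$ and
$H$ are finite groups. Every finite quotient of $G*H$ which contains $G$ and $H$ gives a finite
depth example. As $G*H$ is residually finite, the first relation can appear arbitrarily late.
\item[(2)] For the $A_3$ and $A_4$ subfactors, at index $3+\sqrt5$, there is a similar infinite
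sequence of candidates. Liu \cite{Liu} proved that only the first three exist (see also
\cite{IMP}).
\end{enumerate}
Afzaly, Morrison and Penneys \cite{AMP} describe the second result as contrary to expectation,
and take the scarcity of small index subfactors as evidence of a structure theory still to be
found.

In this paper, we show that the first behavior occurs only for groups.

\begin{thm}\label{thm:subfactors}
For every $d$ there is a $k$ with the following property. Let $N\subset M$ be an irreducible
finite depth ${\rm II}_1$ subfactor of index at most $d$, with an intermediate subfactor
$N\subsetneq Q\subsetneq M$. If $N\subset Q\subset M$ is free to depth $k$, then $N=Q^G$ and
$M=Q\rtimes H$ for outer actions of finite groups $G$ and $H$.
\end{thm}

Being \emph{free to depth $k$} means that the principal graph has as many loops of length $2k$
at its basepoint as that of the free composition; see Definition \ref{defn:depth}. The two halves
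are arbitrary, and the index need not be an integer. We deduce Theorem \ref{thm:subfactors} from
a statement about fusion categories.

\begin{thm}\label{thm:main}
For every $d$ there is an $L$ with the following property. If two nontrivial simple objects of a
unitary fusion category have dimension at most $d$ and are $L$-free, then both are invertible.
\end{thm}

Here \emph{$L$-free} means that there is no relation of size at most $L$ between the two objects;
see Definition \ref{defn:free}. Free products of fusion rings exist, and so do free products of
unitary tensor categories, so the proof has to use finiteness. It does so through the modular data
of the Drinfeld center.

We average the Frobenius--Schur indicators $\nu_c$ over all $c$ prime to the conductor. The result
is a positive trace $\av$ on the fusion ring, which has two properties.
\begin{enumerate}
\item[(1)] It is arithmetic: every element of the integral fusion ring has determinant at least $1$.
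\item[(2)] It is small on every object whose first few tensor powers have no invariant vectors.
\end{enumerate}
In a limit where two objects become free, (2) and positivity force $\av$ to become the free
product trace, apart from two cases which we treat directly. We then find a word in the two objects
whose determinant is less than $1$, contradicting (1).

Several ideas come from elsewhere. We use the indicator formula of Ng and Schauenburg \cite{NS}
and the Galois symmetry of the $S$-matrix \cite{dBG,CoG}. The Galois conjugates of the unit object,
which appear in Proposition \ref{prop:indicator}, are also studied by Schopieray \cite{Sch}.
Property (1) and its passage to limits follow L\"uck \cite{Luck}, and the way we use it goes back
to Burnside's theorem on zeros of characters. Lemma \ref{lem:trace} adapts the usual orthogonality
argument for characters of infinite groups. Proposition \ref{prop:word} was suggested by the work
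of Haagerup and Larsen \cite{HL} on $R$-diagonal operators, and the commutator argument in Lemma
\ref{lem:compress} is in the style of Linnell \cite{Lin} and of Mai, Speicher and Weber \cite{MSW}.

The proof is by compactness, and gives no explicit value for $L$. In particular, it does not recover
the exact count in Liu's theorem. It also says nothing about infinite depth compositions.

\subsection{Outline}

Section \ref{sec:background} fixes notation and states the results we quote, on fusion rings
(Subsection \ref{sec:rings}), the center (Subsection \ref{sec:center}), and determinants
(Subsection \ref{sec:det}).

Section \ref{sec:main} proves Theorem \ref{thm:main}. We construct $\av$ in Subsection
\ref{sec:average}, characterize the free product trace in Subsection \ref{sec:traces}, find a word
of small determinant in Subsection \ref{sec:words}, and combine these in Subsection \ref{sec:proof}.

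Section \ref{sec:applications} proves Theorem \ref{thm:subfactors}, and gives consequences for
Fuss--Catalan planar algebras, fusion categories, and finite quantum groups.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background}\label{sec:background}

See \cite{EGNO} for fusion categories and \cite{NiSp} for free probability.

\begin{nota}
Throughout, $\cC$ is a unitary fusion category with fusion ring $K(\cC)$, and $d_W$ is the dimension
of an object $W$. We use the same letter for an object and its class, so tensor products are written
as products and the dual of $W$ is $W^*$.
\end{nota}

\subsection{Fusion rings and freeness}\label{sec:rings}

The algebra $K(\cC)\otimes\C$ is a finite dimensional C$^*$-algebra in which $\|W\|=d_W$. It has the
faithful tracial state
$$
\tau(W)=\dim\Hom(1,W)=\sum_E \frac{\Tr_E(W)}{f_E},
$$
where $E$ runs over its irreducible representations. The \emph{formal codegree} $f_E>0$ is the scalar
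by which $\sum_Y\Tr_E(Y)Y^*$ acts on $E$, the sum being over simple $Y$; see \cite{Ost}. Applying
$\sigma\in\operatorname{Aut}(\C)$ to the matrices of the simple objects gives another irreducible
representation $E^\sigma$, and $f_{E^\sigma}=\sigma(f_E)$.

\begin{defn}\label{defn:free}
Let $a,b\in\cC$ be simple. An \emph{$a$-letter of size at most $L$} is a nontrivial simple summand of
$(1+a+a^*)^L$, and similarly for $b$. We call $a$ and $b$ \emph{$L$-free} if $\tau(Y_1\cdots Y_r)=0$
whenever $1\le r\le L$ and the $Y_j$ are alternately $a$-letters and $b$-letters of size at most $L$.
\end{defn}

Let $R_1$ and $R_2$ be unital based rings, possibly of infinite rank. Call their nontrivial basis
elements \emph{letters}. The free product ring $R_1*R_2$ has a basis of \emph{reduced words}, whose
letters come alternately from $R_1$ and $R_2$, and its structure constants are nonnegative. The
coefficient of the empty word is a tracial state $\tau_*$, for which $R_1$ and $R_2$ are free.

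We call a reduced word \emph{hyperbolic} if its length is even and nonzero. The powers of a hyperbolic
word are again reduced words.

\subsection{Indicators and the center}\label{sec:center}

Let $F\colon Z(\cC)\to\cC$ be the forgetful functor. Let $S$ be the unitary $S$-matrix of $Z(\cC)$, and
let $T$ be the diagonal matrix of twists $\theta_Z$. Thus $S$ is symmetric and $S_{1Z}=d_Z/\dim\cC>0$.
The matrix $S^2$ is the duality permutation, which commutes with $T$, and $\overline S=S^3$. Since
$Z(\cC)$ is a center, $(ST)^3=S^2$, that is,
\begin{equation}\label{eq:modular}
STS=T^{-1}ST^{-1}.
\end{equation}
Choose $n$ so that every $\theta_Z$ is an $n$-th root of unity and $S$ has entries in $\Q(\zeta_n)$. For
$c\in(\Z/n)^\times$, let $\sigma_c$ be the automorphism $\zeta_n\mapsto\zeta_n^c$. We quote three facts.

\begin{enumerate}
\item[(F1)] \cite{dBG,CoG} For each $c$ there are a permutation $\hat\sigma_c$ of the simple objects and
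signs $\epsilon_c$ such that $\sigma_c(S_{Z'Z})=\epsilon_c(Z')S_{\hat\sigma_c(Z'),Z}$.

\item[(F2)] \cite[Theorem 4.1 and Proposition 4.5]{NS} For an object $W\in\cC$, the positive measure
$$
\lambda_W=\sum_Z S_{1Z}\,\dim\Hom(FZ,W)\,\delta_{\theta_Z}
$$
has total mass $d_W$. For $m\ge1$, its moment $\int\theta^m\,d\lambda_W$ is the Frobenius--Schur indicator
$\nu_m(W)$, which is the trace of the rotation on $\Hom(1,W^m)$.

\item[(F3)] \cite[Theorem 2.13]{Ost} For each $E$ there is a simple $Z_E\in Z(\cC)$ such that every $FZ$
acts on $E$ as the scalar $S_{Z,Z_E}/S_{1,Z_E}$. Moreover $S_{1,Z_E}=1/f_E$, and $FZ_E$ contains $1$.
\end{enumerate}

The probability measure $\lambda_1$ has first moment $\nu_1(1)=1$, so it is concentrated at $1$. Hence
$\theta_{Z_E}=1$ for all $E$.

\subsection{Determinants}\label{sec:det}

Let $(\cM,\phi)$ be a von Neumann algebra with a faithful normal tracial state. For $x\in\cM$, write
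$s_\ell(x)$ and $s_r(x)$ for the left and right support projections, and $\rk(x)$ for their common trace.
If $\mu_{x^*x}$ is the spectral distribution of $x^*x$, put
$$
D_\phi(x)=\frac12\int_{(0,\infty)}\log t\;d\mu_{x^*x}(t)\in[-\infty,\infty).
$$
This is the logarithm of the Fuglede--Kadison determinant, with the kernel discarded. We omit $\phi$ when
it is clear. Note that $D(x^*)=D(x)$.

\begin{lem}\label{lem:det}
Let $x,y\in\cM$ be nonzero.
\begin{enumerate}
\item[(1)] If $\rho=\rk(x)$, then $D(x)\le\frac\rho2\log\big(\phi(x^*x)/\rho\big)$. The inequality is
strict unless $x^*x$ is a multiple of a projection.
\item[(2)] If $s_r(x)=s_\ell(y)$, then $s_\ell(xy)=s_\ell(x)$, $s_r(xy)=s_r(y)$, and $D(xy)=D(x)+D(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is Jensen's inequality. In (2), the claims about supports are clear. Since $\cM$ is finite, there
are partial isometries $u$ from $1-s_r(x)$ onto $1-s_\ell(x)$, and $v$ from $1-s_r(y)$ onto $1-s_\ell(y)$.
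Then $(x+u)(y+v)=xy+uv$. The logarithms of the Fuglede--Kadison determinants of $x+u$, $y+v$ and $xy+uv$
are $D(x)$, $D(y)$ and $D(xy)$. That determinant is multiplicative on all of $\cM$, with the value $0$
allowed \cite{HS}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Galois averages and free words}\label{sec:main}

\subsection{The averaged trace}\label{sec:average}

\begin{prop}\label{prop:indicator}
Let $c\geq 1$ be prime to $n$. For every object $W\in\cC$,
$$
\nu_c(W)=\sum_E\frac{\Tr_E(W)}{\sigma_c^{-1}(f_E)},
$$
and this number is a nonnegative integer. In particular, $\nu_c$ extends to a faithful tracial state on
$K(\cC)\otimes\C$.
\end{prop}

\begin{proof}
Let $\iota$ be the integer vector with entries $\iota_Z=\dim\Hom(FZ,W)=\tau((FZ)^*W)$. By (F3),
\begin{equation}\label{eq:iota}
\iota_Z=\sum_E\overline{S_{Z,Z_E}}\,\Tr_E(W).
\end{equation}
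Since $\overline S=S\cdot S^2$ and $\theta_{Z_E}=1$, we can write $\iota=S\xi$ with $T\xi=\xi$. By
\eqref{eq:modular}, $ST\iota=T^{-1}\iota$. In coordinates,
\begin{equation}\label{eq:ST}
\sum_Z S_{Z'Z}\,\theta_Z\,\iota_Z=\theta_{Z'}^{-1}\iota_{Z'}.
\end{equation}
By (F1), we can choose $Z'$ and a sign $\epsilon$, independent of $W$, with
$\sigma_c(S_{Z'Z})=\epsilon S_{1Z}$ for all $Z$. Apply $\sigma_c$ to \eqref{eq:ST} and use (F2). Also
substitute the real numbers $S_{Z',Z_E}=\epsilon/\sigma_c^{-1}(f_E)$ into \eqref{eq:iota}. We get
$$
\epsilon\,\nu_c(W)=\theta_{Z'}^{-c}\,\iota_{Z'}
\qquad\text{and}\qquad
\iota_{Z'}=\epsilon\sum_E\frac{\Tr_E(W)}{\sigma_c^{-1}(f_E)}.
$$
For $W=1$, the last sum is $\sigma_c^{-1}(\tau(1))=1$. As $\iota_{Z'}\ge0$, this gives $\epsilon=1$, and then
$\nu_c(1)=1$ gives $\theta_{Z'}^{-c}=1$. This proves the formula, and shows that $\nu_c(W)=\iota_{Z'}$.
Finally, each $\sigma_c^{-1}(f_E)$ is a formal codegree, so it is positive.
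\end{proof}

\begin{defn}
The \emph{averaged trace} of $\cC$ is the tracial state
$$
\av=\frac1{\varphi(n)}\sum_{c\in(\Z/n)^\times}\nu_c=\sum_E w_E\Tr_E,
\qquad
w_E=\frac1{\varphi(n)}\sum_{c\in(\Z/n)^\times}\frac1{\sigma_c(f_E)},
$$
where $\varphi$ is Euler's function. The weights satisfy $w_{E^\sigma}=w_E>0$, and do not depend on the
choice of $n$.
\end{defn}

\begin{lem}\label{lem:arithmetic}
For every $x\in K(\cC)$, we have $D_{\av}(x)\ge0$.
\end{lem}

\begin{proof}
The eigenvalues of $x^*x$ are nonnegative algebraic integers. An eigenvalue $t$ has the same multiplicity
in $E$ as $\sigma(t)$ has in $E^\sigma$. So the distribution of $x^*x$ with respect to $\av$ gives equal mass
to Galois conjugate points. The product of the conjugates of a nonzero eigenvalue is a positive integer, so
each Galois orbit contributes a nonnegative amount to $D_{\av}(x)$.
\end{proof}

\begin{lem}\label{lem:small}
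There is a universal sequence $\varepsilon_m\to0$ such that if $W$ is an object of $\cC$ with $\tau(W^j)=0$
for $1\le j\le m$, then $0\le\av(W)\le\varepsilon_md_W$.
\end{lem}

\begin{proof}
By (F2), the moments of $\lambda_W$ of orders $\pm1,\dots,\pm m$ vanish. So for $|\zeta|=1$,
$$
(m+1)^2\,\lambda_W(\{\zeta\})\le\int\Big|\sum_{j=0}^m(\overline\zeta\theta)^j\Big|^2d\lambda_W(\theta)=(m+1)\,d_W.
$$
Thus every atom of $\lambda_W$ has mass at most $d_W/(m+1)$.

If $\theta$ has order $r$ dividing $n$, then the average of $\theta^c$ over $c\in(\Z/n)^\times$ is
$\mu(r)/\varphi(r)$, where $\mu$ is the M\"obius function. There are $\varphi(r)$ roots of unity of order $r$.
Treating the orders $r\le\sqrt m$ and $r>\sqrt m$ separately gives
$$
\av(W)\le d_W\Big(\frac{\sqrt m}{m+1}+\max_{r>\sqrt m}\frac1{\varphi(r)}\Big).
$$
The lower bound follows from Proposition \ref{prop:indicator}.
\end{proof}

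It is important that $\varepsilon_m$ does not depend on $n$, or on the field generated by the dimensions.

\subsection{Traces on free products}\label{sec:traces}

\begin{lem}\label{lem:trace}
Suppose that $R_1$ and $R_2$ each have a letter, and that one of them has at least two. If $\phi$ is a
tracial state on $(R_1*R_2)\otimes\C$ which vanishes on all hyperbolic words, then $\phi=\tau_*$.
\end{lem}

\begin{proof}
Let $V_j$ be the span of the nonempty reduced words whose first and last letters both lie in $R_j$. By
hypothesis, $\phi$ vanishes on $V_1V_2$ and on $V_1V_2V_1V_2$.

We first note that if $w$ and $w'$ are reduced words of the same length which end in $R_j$, then
\begin{equation}\label{eq:ww}
w^*w'\in\delta_{w,w'}1+V_j.
\end{equation}
This is clear for letters. For $w=v\ell$ and $w'=v'\ell'$, it follows by induction from
$w^*w'=\ell^*(v^*v')\ell'$. Since $v^*v-1$ and $\ell\ell^*-1$ lie in different spaces $V_1,V_2$, we also have
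$$
\phi(w^*w)=\phi(v^*v\,\ell\ell^*)=\phi(v^*v)+\phi(\ell\ell^*)-1.
$$
So for words in a fixed finite set of letters, $\phi(w^*w)$ grows at most linearly with the length.

Let $y$ be a letter of $R_1$. Using three fixed letters, we can form a set $\Omega_r$ of at least
$2^{\lfloor r/2\rfloor}$ reduced words of length $r$ which end in $R_2$. For $w\in\Omega_r$, put $x_w=wyw^*$.
By \eqref{eq:ww},
$$
\phi(x_w)=\phi(y\,w^*w)=\phi(y),
\qquad
\phi(x_w^*x_{w'})=\phi\big(y^*(w^*w')\,y\,(w'^*w)\big).
$$
The second expression is zero for $w\ne w'$. For $w=w'$, write $w^*w=1+u$ with $u\in V_2$. Since $yy^*$ and
$y^*y$ lie in $1+V_1$,
$$
\phi(x_w^*x_w)=\phi(y^*y)+\phi(yy^*u)+\phi(y^*yu)+\phi(y^*uyu)=\phi(y^*y)+2\phi(u)\le Cr,
$$
where $C$ does not depend on $r$. The Cauchy--Schwarz inequality for $1$ and $\sum_w x_w$ now gives
$$
|\Omega_r|^2\,|\phi(y)|^2\le|\Omega_r|\,Cr.
$$
Letting $r\to\infty$, we find $\phi(y)=0$. The same argument applies to the letters of $R_2$.

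It remains to treat reduced words $y\,v\,y'$ of odd length at least $3$. We have
$\phi(yvy')=\phi(v\,y'y)$, and $v\,y'y$ is a combination of hyperbolic words and the shorter word $v$. So
$\phi(yvy')=0$ by induction.
\end{proof}

\subsection{Words of small determinant}\label{sec:words}

\begin{lem}\label{lem:compress}
Let $b\in(\cM,\phi)$ satisfy $\phi(b)=0$ and $\phi(b^*b)=1$. Let $e\in\cM$ be a projection which is
$*$-free from $b$, and whose trace $\alpha$ satisfies $0<\alpha<1$ and $\alpha\le\rk(b)$. Then both supports
of $ebe$ equal $e$, and
$$
D(ebe)<\frac\alpha2\log\alpha.
$$
\end{lem}

\begin{proof}
We may assume that $\cM$ is the free product of $\cM_1=W^*(e)$ and $\cM_2=W^*(b)$. Then
$L^2(\cM)=\C1\oplus H_1\oplus H_2$, where $H_j$ is the closed span of the alternating products of trace zero
elements whose \emph{last} factor is in $\cM_j$. Left multiplication by $\cM_2$ preserves $H_1$, and left
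multiplication by $\cM_1$ preserves $H_2$. So if $\Pi$ and $P$ are the projections onto $H_1$ and $\C1$, then
$$
[\Pi,b]=0\qquad\text{and}\qquad[\Pi,e]=eP-Pe.
$$
Put $x=ebe$. It follows that
\begin{equation}\label{eq:comm}
[\Pi,x]=ePbe-Px+xP-ebPe.
\end{equation}

Let $p=e-s_r(x)$ and $q=e-s_\ell(x)$. These projections have the same trace, and $xp=0=qx$. Multiplying
\eqref{eq:comm} by $q$ on the left and $p$ on the right gives $qPbp=qbPp$. Evaluating at $\xi\in\cM$,
$$
\phi(bp\xi)\,q=\phi(p\xi)\,qb.
$$
Suppose $p\ne0$. Taking traces shows that $bp=\gamma p$, where $\gamma=\phi(qb)/\phi(q)$. Then
$0=xp=\gamma p$, so $bp=0$ and $p\le e\wedge(1-s_r(b))$. But $e$ and $1-s_r(b)$ are free projections whose
traces have sum at most $1$, so their meet is zero \cite[Example 3.6.7]{VDN}. Hence $p=q=0$.

The free cumulants of order $m$ of $x,x^*$ in $(e\cM e,\alpha^{-1}\phi)$ are $\alpha^{m-1}$ times those of
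$b,b^*$ \cite[Lecture 14]{NiSp}. As $\phi(b)=0$, we have
$\kappa_4(b^*,b,b^*,b)=\phi((b^*b)^2)-2\ge-1$. Therefore
$$
\alpha^{-1}\phi(x^*x)=\alpha,
\qquad
\alpha^{-1}\phi\big((x^*x)^2\big)=2\alpha^2+\alpha^3\kappa_4(b^*,b,b^*,b)\ge\alpha^2(2-\alpha)>\alpha^2.
$$
So $x^*x$ is not a multiple of $e$, and Lemma \ref{lem:det}(1) gives the strict inequality.
\end{proof}

\begin{prop}\label{prop:word}
Let $a,b\in(\cM,\phi)$ be $*$-free, with $\phi(a)=\phi(b)=0$ and $\phi(a^*a)=\phi(b^*b)=1$. If $a$ and $b$ are
not both unitary, then some word $w$ in $a,a^*,b,b^*$ has $D(w)<0$.
\end{prop}

\begin{proof}
By symmetry, we may assume $\alpha=\rk(a)\le\rk(b)$. If $\alpha=1$, then by Lemma \ref{lem:det}(1) we can take
$w$ to be whichever of $a$ and $b$ is not unitary.

Suppose $\alpha<1$. The projections $e=s_r(a)$ and $f=s_\ell(a)$ have trace $\alpha$, and each is $*$-free from
$b$. Consider
$$
w_m=(a\,b\,a^*b)^m a=\big(a\,(ebe)\,a^*(fbf)\big)^m a.
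$$
By Lemma \ref{lem:compress}, the right support of each factor is the left support of the next. So by Lemma
\ref{lem:det}(2),
$$
D(w_m)=D(a)+m\big(2D(a)+D(ebe)+D(fbf)\big).
$$
Now $2D(a)\le-\alpha\log\alpha$ by Lemma \ref{lem:det}(1), while $D(ebe)+D(fbf)<\alpha\log\alpha$ by Lemma
\ref{lem:compress}. Hence $D(w_m)<0$ for large $m$.
\end{proof}

\begin{ex}
Let $a$ be the two dimensional irreducible representation of $S_3$, and let $b$ be a free invertible object of
order two. Then $a$ has eigenvalues $2,0,-1$ with weights $\frac16,\frac12,\frac13$, so $D(a)=\frac16\log2$. Its
support $e$ has trace $\frac12$, and $ebe$ has the arcsine distribution on $[-1,1]$, so
$D(ebe)=-\frac12\log2$. Thus $D(aba)=-\frac16\log2$. This is the obstruction for the free composition of the
$A_5$ and $A_3$ subfactors, at index $6$.
\end{ex}

\subsection{The proof of Theorem \ref{thm:main}}\label{sec:proof}

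Lemma \ref{lem:trace} does not apply when both rings have rank two, so we need one more observation. Call a
simple object $a$ \emph{Fibonacci} if $a^2=1+a$.

\begin{lem}\label{lem:fib}
If $a,a'\in\cC$ are Fibonacci objects, then $\av(aa')\ge\frac12$.
\end{lem}

\begin{proof}
Enlarge $n$ so that it also works for the subcategories generated by $a$ and by $a'$. Then $5$ divides $n$. Let
$c$ be prime to $n$, with $c\equiv\pm2\pmod5$, so that $\sigma_c(\sqrt5)=-\sqrt5$. By (F2), $\nu_c(a)$ can be computed
in the subcategory generated by $a$. There $a$ has eigenvalues $(1\pm\sqrt5)/2$, with formal codegrees
$(5\pm\sqrt5)/2$. By Proposition \ref{prop:indicator},
$$
\nu_c(a)=\frac{1+\sqrt5}{5-\sqrt5}+\frac{1-\sqrt5}{5+\sqrt5}=1,
$$
and likewise $\nu_c(a')=1$. The self-adjoint element $a+a'-2$ is nonzero and $\nu_c$ is faithful, so
$$
0<\nu_c\big((a+a'-2)^2\big)=2+2+4+2\nu_c(aa')-4-4=2\nu_c(aa').
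$$
Thus the integer $\nu_c(aa')$ is at least $1$ for half of all $c\in(\Z/n)^\times$. It is nonnegative for the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose not. Then for every $i$, there are a unitary fusion category $\cC_i$ and nontrivial simple objects
$a_i,b_i\in\cC_i$ of dimension at most $d$ which are $i$-free, and are not both invertible. We may assume that $a_i$
is not invertible. Write $\av^i$ for the averaged trace of $\cC_i$.

\emph{Step 1: passing to a limit.}
For each $r$, the objects $(1+a_i+a_i^*)^r$ and $(1+b_i+b_i^*)^r$ have bounded dimension. So there are only finitely
many possibilities for the fusion rules and duals of their simple summands. By a diagonal argument, we may assume that
the fusion rings of the subcategories generated by $a_i$ and by $b_i$ converge to based rings $R_1\ni a$ and
$R_2\ni b$.

Put $R=R_1*R_2$. Each $x\in R$ determines an element $x_i\in K(\cC_i)$ for all large $i$, and any given relation
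involving sums, products and duals holds among the $x_i$ for large $i$. The norms $\|x_i\|$ are bounded. Passing to a
further subsequence, we obtain a tracial state
$$
\phi(x)=\lim_i\av^i(x_i)\qquad\text{on } R\otimes\C.
$$

If $w$ is a hyperbolic word and $m$ is fixed, then $w,w^2,\dots,w^m$ are nonempty reduced words. Since $a_i$ and $b_i$
are $i$-free, $\tau(w_i^j)=0$ for $1\le j\le m$ and large $i$. By Lemma \ref{lem:small}, $\phi(w)=0$.

\emph{Step 2: identifying the trace.}
Suppose $R_1$ and $R_2$ each have only one letter. Then for large $i$, each of $a_i$ and $b_i$ generates a fusion
category of rank two. By \cite{Ost2}, $a_i$ is Fibonacci, and $b_i$ is either Fibonacci or invertible of order two. Put
$a'=b$ in the first case, and $a'=bab$ in the second. Then $a'_i$ is Fibonacci and $aa'$ is hyperbolic. Lemma
\ref{lem:fib} gives $\phi(aa')\ge\frac12$, contradicting Step 1.

So Lemma \ref{lem:trace} applies, and $\phi=\tau_*$.

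\emph{Step 3: the determinant.}
As the norms $\|x_i\|$ are bounded, $R$ acts by bounded operators in the GNS representation of $\phi$. In the resulting
tracial von Neumann algebra, $a$ and $b$ are $*$-free. They are letters, so $\phi(a)=\phi(b)=0$ and
$\phi(a^*a)=\phi(b^*b)=1$. Since $a_i$ is not invertible, $\phi((a^*a)^2)\ge2$, so $a$ is not unitary. By Proposition
\ref{prop:word}, there is $x\in R$ with $D_\phi(x)<0$.

The distributions of $x_i^*x_i$ with respect to $\av^i$ are supported in a fixed interval $[0,C]$. Their moments
converge, so they converge weakly to the distribution of $x^*x$. The function on $[0,C]$ which equals $\log t$ for $t>0$,
and $0$ at $t=0$, is upper semicontinuous and bounded above. Hence, by Lemma \ref{lem:arithmetic},
$$
D_\phi(x)\ge\limsup_i D_{\av^i}(x_i)\ge0.
$$
This is a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
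\section{Applications}\label{sec:applications}

\subsection{Compositions of subfactors}

Let $N\subset M$ be an irreducible finite index subfactor with planar algebra $P_\bullet$, and let
$N\subsetneq Q\subsetneq M$. Put $X_1={}_NL^2(Q)_Q$ and $X_2={}_QL^2(M)_M$, and consider the self-dual $Q$--$Q$ bimodules
$$
A=X_1^*X_1\qquad\text{and}\qquad B=X_2X_2^*.
$$
They have dimensions $[Q:N]$ and $[M:Q]$, and each contains the unit exactly once. Let $\cA$ and $\cB$ be the categories
they generate. The number of loops of length $2k$ at the basepoint of the principal graph of $N\subset M$ is
$$
\dim P_{k,+}=\dim\Hom\big(1,(X_1X_2X_2^*X_1^*)^k\big)=\tau\big((AB)^k\big).
$$
Expanding $(AB)^k=\sum_w m_w\,w$ in the reduced words of $K(\cA)*K(\cB)$, we get
\begin{equation}\label{eq:loops}
\dim P_{k,+}=\tau_*\big((AB)^k\big)+\sum_{w\ne1}m_w\,\tau(w),
\end{equation}
where every term is nonnegative. The first term on the right is the number of loops for the free composition
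\cite{BJ2}, and depends only on the principal graphs of the two halves.

\begin{defn}\label{defn:depth}
We say $N\subset Q\subset M$ is \emph{free to depth $k$} if $\dim P_{k,+}=\tau_*((AB)^k)$.
\end{defn}

\begin{proof}[Proof of Theorem \ref{thm:subfactors}]
Let $L$ be as in Theorem \ref{thm:main}, and take any $k\ge L^2$. Every simple object in the category $\cC$ generated by
$A$ and $B$ is a summand of some
$$
(AB)^jA=X_1^*\,(X_1X_2X_2^*X_1^*)^j\,X_1.
$$
As $N\subset M$ has finite depth, $\cC$ is a unitary fusion category.

Let $a$ and $b$ be any nontrivial simple summands of $A$ and $B$. They exist because both indices exceed $1$, and they
have dimension at most $d$. Since $A$ and $B$ contain $1$, each letter of size at most $L$ occurs in $(AB)^L$. So every
word in Definition \ref{defn:free} has $m_w>0$. By \eqref{eq:loops}, $a$ and $b$ are $L$-free. By Theorem
\ref{thm:main}, they are invertible.

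Thus $A$ and $B$ are sums of invertible bimodules. An irreducible finite index subfactor with this property is a crossed
product by an outer action of a finite group \cite{PP}. Applying this to $Q\subset M$ gives $M=Q\rtimes H$. Applying it to
the basic construction of $N\subset Q$ gives $N=Q^G$.
\end{proof}

\begin{remark}
The exception in Theorem \ref{thm:subfactors} is necessary. Given nontrivial finite groups $G,H$ and $k\geq 1$, choose a
finite quotient of $G*H$ in which no nonempty reduced word of length at most $2k$ is trivial. Let it act outerly on the
hyperfinite ${\rm II}_1$ factor $Q$. Then $Q^G\subset Q\subset Q\rtimes H$ is irreducible, has finite depth, and is free to
depth $k$.
\end{remark}

The smallest possible planar algebra of a composition is the Fuss--Catalan planar algebra $FC_\bullet$ of \cite{BJ1}. It is
the free composition of two Temperley--Lieb planar algebras, and is always contained in $P_\bullet$.

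\begin{cor}
For every $d$ there is a $k$ such that if $N\subset M$ is irreducible, has finite depth and index in $(4,d]$, and
$N\subsetneq Q\subsetneq M$, then $P_{k,+}\ne FC_{k,+}$.
\end{cor}

\begin{proof}
Take $k\ge2$ as in Theorem \ref{thm:subfactors}, and suppose $P_{k,+}=FC_{k,+}$. The free composition lies between
$FC_\bullet$ and $P_\bullet$, so the composition is free to depth $k$. Hence $A$ and $B$ are the sums of the elements of
nontrivial groups $G$ and $H$. Taking partial traces gives $P_{2,+}=FC_{2,+}$, so
$$
3=\dim P_{2,+}\ge\tau_*\big((AB)^2\big)=|G|+|H|-1.
$$
Thus $|G|=|H|=2$, and the index is $4$.
\end{proof}

\subsection{Fusion categories and quantum groups}

Say that subcategories $\cA,\cB\subset\cC$ are \emph{free to length $L$} if $\tau(w)=0$ for every nonempty reduced word $w$
in $K(\cA)*K(\cB)$ of length at most $L$.

\begin{cor}\label{cor:fusion}
Let $\cA$ and $\cB$ be nontrivial unitary fusion categories. The following are equivalent.
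\begin{enumerate}
\item[(1)] For every $L$, some unitary fusion category contains $\cA$ and $\cB$ as fusion subcategories which are free to
length $L$.
\item[(2)] $\cA$ and $\cB$ are pointed.
\end{enumerate}
\end{cor}

\begin{proof}
For $(1)\Rightarrow(2)$, apply Theorem \ref{thm:main} to each pair of nontrivial simple objects $a\in\cA$ and $b\in\cB$.

For $(2)\Rightarrow(1)$, write $\cA=\mathrm{Vec}_G^\omega$ and $\cB=\mathrm{Vec}_H^{\omega'}$. Choose a finite quotient
$\Gamma$ of $G*H$ in which no nonempty reduced word of length at most $L$ is trivial, and through which $G*H\to G\times H$
factors. Pull $\omega\times\omega'$ back to $\Gamma$, and take the associated pointed category.
\end{proof}

Call a Hopf $*$-algebra \emph{residually finite} if each of its finite dimensional subspaces is mapped injectively by some
morphism to a finite dimensional Hopf C$^*$-algebra. Residual finiteness of free products of finite groups has no quantum
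extension in this sense.

\begin{cor}
Let $H_1$ and $H_2$ be finite dimensional Hopf C$^*$-algebras of dimension greater than $1$. Their free product is residually
finite if and only if both are group algebras.
\end{cor}

\begin{proof}
For group algebras, this is the residual finiteness of a free product of finite groups. Conversely, Wang \cite{Wang} showed
that the irreducible corepresentations of $H_1*H_2$ are the reduced words in those of $H_1$ and $H_2$. Choose a morphism which
is injective on the span of the matrix coefficients of all reduced words of length at most $L$, including the empty word.
These words remain irreducible and pairwise inequivalent over the target. So the corepresentation categories of $H_1$ and $H_2$
are free to length $L$ in that of the target. By Corollary \ref{cor:fusion}, they are pointed, which means that $H_1$ and $H_2$
are group algebras.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
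\begin{thebibliography}{EGNO}

\bibitem[AMP]{AMP} N.~Afzaly, K.~Morrison and D.~Penneys, \emph{The classification of subfactors with index at most
$5\frac14$}, arXiv:1509.00038.

\bibitem[BH]{BH} D.~Bisch and U.~Haagerup, \emph{Composition of subfactors: new examples of infinite depth subfactors},
Ann. Sci. \'Ecole Norm. Sup. \textbf{29} (1996).

\bibitem[BJ1]{BJ1} D.~Bisch and V.~F.~R. Jones, \emph{Algebras associated to intermediate subfactors}, Invent. Math.
\textbf{128} (1997).

\bibitem[BJ2]{BJ2} D.~Bisch and V.~F.~R. Jones, \emph{A note on free composition of subfactors}, in Geometry and physics
(Aarhus, 1995), Dekker, 1997.

\bibitem[BP]{BP} S.~Bigelow and D.~Penneys, \emph{Principal graph stability and the jellyfish algorithm}, Math. Ann.
\textbf{358} (2014).

\bibitem[CaG]{CG} F.~Calegari and Z.~Guo, \emph{Abelian spiders}, arXiv:1502.00035.

\bibitem[CMS]{CMS} F.~Calegari, K.~Morrison and N.~Snyder, \emph{Cyclotomic integers, fusion categories, and subfactors},
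arXiv:1004.0665.

\bibitem[CoG]{CoG} A.~Coste and T.~Gannon, \emph{Remarks on Galois symmetry in rational conformal field theories},
Phys. Lett. B \textbf{323} (1994).

\bibitem[dBG]{dBG} J.~de Boer and J.~Goeree, \emph{Markov traces and ${\rm II}_1$ factors in conformal field theory},
Comm. Math. Phys. \textbf{139} (1991).

\bibitem[EGNO]{EGNO} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[HL]{HL} U.~Haagerup and F.~Larsen, \emph{Brown's spectral distribution measure for $R$-diagonal elements in finite
von Neumann algebras}, J. Funct. Anal. \textbf{176} (2000).

\bibitem[HS]{HS} U.~Haagerup and H.~Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann
algebra}, Math. Scand. \textbf{100} (2007).

\bibitem[IMP]{IMP} M.~Izumi, K.~Morrison and D.~Penneys, \emph{Quotients of $A_2*T_2$}, Canad. J. Math. \textbf{68} (2016).

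\bibitem[Lin]{Lin} P.~Linnell, \emph{Division rings and group von Neumann algebras}, Forum Math. \textbf{5} (1993).

\bibitem[Liu]{Liu} Z.~Liu, \emph{Composed inclusions of $A_3$ and $A_4$ subfactors}, Adv. Math. \textbf{279} (2015).

\bibitem[L\"u]{Luck} W.~L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct.
Anal. \textbf{4} (1994).

\bibitem[MSW]{MSW} T.~Mai, R.~Speicher and M.~Weber, \emph{Absence of algebraic relations and of zero divisors under the
assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017).

\bibitem[NgS]{NS} S.-H. Ng and P.~Schauenburg, \emph{Frobenius--Schur indicators and exponents of spherical categories},
Adv. Math. \textbf{211} (2007).

\bibitem[NiS]{NiSp} A.~Nica and R.~Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge Univ. Press,
2006.

\bibitem[O1]{Ost2} V.~Ostrik, \emph{Fusion categories of rank 2}, Math. Res. Lett. \textbf{10} (2003).

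\bibitem[O2]{Ost} V.~Ostrik, \emph{Pivotal fusion categories of rank 3}, Mosc. Math. J. \textbf{15} (2015).

\bibitem[Po]{Popa} S.~Popa, \emph{An axiomatization of the lattice of higher relative commutants of a subfactor}, Invent.
Math. \textbf{120} (1995).

\bibitem[PP]{PP} M.~Pimsner and S.~Popa, \emph{Entropy and index for subfactors}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19}
(1986).

\bibitem[Sch]{Sch} A.~Schopieray, \emph{The dimension block of a spherical fusion category}, arXiv:2609.35287.

\bibitem[VDN]{VDN} D.~Voiculescu, K.~Dykema and A.~Nica, \emph{Free random variables}, Amer. Math. Soc., 1992.

\bibitem[Wa]{Wang} S.~Wang, \emph{Free products of compact quantum groups}, Comm. Math. Phys. \textbf{167} (1995).

\end{thebibliography}
\end{document}
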